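\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Everywhere Divergent Fourier Series]
{Martingales of Large Variation and Everywhere Divergent Walsh--Fourier Series in $L(\log L)^{3/4-\varepsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi,\psi\geq1$ be nondecreasing functions such that
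$$
\varphi(t)\psi(t)=o\big((\log t)^{3/4}\big)\qquad(t\to\infty).
$$
We construct a function $f$, lying in the Orlicz class $L\varphi(L)$ and in the dyadic Hardy space $H_1$, whose Walsh--Fourier partial sums satisfy $\limsup_n|s_nf(x)|/\psi(n)=\infty$ at every point. The best exponent known before was Bochkarev's $1/2$. In particular, $L\sqrt{\log L}$ is not a class of almost everywhere convergence for the Walsh system. The theorem holds for all bounded Vilenkin systems, and every Vilenkin system has everywhere divergent Fourier series in $L(\log L)^\alpha$ for each $\alpha<3/4$. An application to variable martingale Hardy spaces with $p_-=1$ is given. For the trigonometric system we obtain everywhere divergence under the condition $\varphi(t)\psi(t)=o(\sqrt{\log t})$, which removes the iterated logarithm from Konyagin's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $s_nf$ denote the $n$th partial sum of the Walsh--Fourier series, or of the trigonometric Fourier series, of an integrable function $f$. For a nondecreasing function $\varphi\geq1$, the class $L\varphi(L)$ consists of the functions $f$ for which $|f|\varphi(|f|)$ is integrable. A central question about both systems is how fast $\varphi$ must grow in order that $s_nf\to f$ almost everywhere for all $f\in L\varphi(L)$. Closely tied to it is the question of how fast $s_nf$ can grow when $f$ is merely integrable.

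On the positive side, Carleson \cite{Ca} and Hunt \cite{Hu} proved almost everywhere convergence of trigonometric series in $L_p$, $p>1$. Antonov \cite{An} reached $L\log L\log\log\log L$, and a recent preprint \cite{OA} reaches $L\log L$. For the Walsh system, Billard \cite{Bi} treated $L_2$, Sj\"olin \cite{Sj} treated $L\log L\log\log L$, and Sj\"olin and Soria \cite{SS} obtained Antonov's class. Gosselin \cite{Go} extended the $L_p$ theorem to bounded Vilenkin systems.

The negative results begin with Kolmogorov's everywhere divergent trigonometric Fourier series \cite{Kol}. Walsh analogues were found by Stein \cite{St} and Schipp \cite{Sc}. Moon \cite{Mo} gave examples in $L(\log\log L)^{1-\varepsilon}$, Ladhawala and Pankratz \cite{LP} in the dyadic Hardy space $H_1$, and Simon \cite{Si} for Vilenkin systems. Konyagin \cite{K1} was the first to reach a power of the logarithm. He proved that $L\varphi(L)$ contains a function with everywhere divergent trigonometric Fourier series whenever
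\begin{equation}\label{kon}
\varphi(t)=o\Big(\sqrt{\log t/\log\log t}\,\Big).
\end{equation}
Bochkarev \cite{Bo} then proved the corresponding statement for the Walsh system under the weaker condition
\begin{equation}\label{boc}
\varphi(t)=o\big(\sqrt{\log t}\,\big).
\end{equation}
To our knowledge, neither \eqref{kon} nor \eqref{boc} has been improved since. We refer to \cite{SWS,K2,Ep} for surveys and to \cite{WXY} for recent work on subsequences of partial sums.

The same boundary appears in the theory of variable exponents. Jiao, Weisz, Wu and Zhou \cite{JWWZ} developed the variable martingale Hardy spaces. Under a regularity condition on $p(\cdot)$, they showed that Walsh--Fourier series converge in $L_{p(\cdot)}$ if $p_->1$, and they passed to Fej\'er means when $p_-\leq1$. Adamadze and Kopaliani \cite{AK} described all exponents with $1<p_-\leq p_+<\infty$ for which norm convergence holds. When $p_-=1$, pointwise convergence of the partial sums leads back to the question above; see \cite{EGK} for the trigonometric case.

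In this paper we show that the square root of the logarithm is not the threshold for the Walsh system. Our main result (Theorem \ref{t-main}) is that, if $\varphi,\psi\geq1$ are nondecreasing and
$$
\varphi(t)\psi(t)=o\big((\log t)^{3/4}\big),
$$
then some $f\in L\varphi(L)\cap H_1$ satisfies
\begin{equation}\label{div}
\limsup_{n\to\infty}\frac{|s_nf(x)|}{\psi(n)}=\infty\qquad\text{for every }x.
\end{equation}
Thus Walsh--Fourier series can diverge everywhere in $L(\log L)^\alpha$ for every $\alpha<3/4$, and the estimate $s_nf=O((\log n)^\alpha)$ can fail everywhere for an integrable $f$. The theorem holds for all bounded Vilenkin systems. Its first consequence holds for all Vilenkin systems (Theorem \ref{t-vil}). Our second result (Theorem \ref{t-trig}) is that, for the trigonometric system, \eqref{kon} can be replaced by \eqref{boc}. We do not prove that either exponent is optimal.

The proof rests on the fact that a suitable block of Walsh partial sums is a martingale transform, whose coefficients are the low binary digits of the index. We arrange that these coefficients can be chosen freely at each point, so that the block becomes comparable to the total variation of a bounded martingale. The majority function of $\ell$ digits has variation of order $\sqrt\ell$. We use $J$ majorities in succession. Their plain product is of no use, because the later factors average out and destroy the earlier martingale differences. Each majority is therefore preceded by a label taking about $J$ values. It is switched on at $y$ only if $y$ has the same label as the point $x$ at which the partial sum is evaluated. Along the path of $x$ every majority is switched on in its turn, while each later one is still off with probability $1-O(1/J)$. This gives variation $J\sqrt\ell$ at the cost of about $J\ell+J^2$ digits. The choices $J=1$ and $\ell=1$ lead to the exponent $1/2$, and $\ell=J$ leads to $3/4$.

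Two ingredients come from earlier work. Prescribing the values of high-frequency characters on the support of the function is the mechanism of the classical examples \cite{Kol,St,Sc}. Comparing short labels in place of long strings is the fingerprinting method of communication complexity. Alman and Williams \cite{AW} used a sum of such comparisons to bound the probabilistic rank of the order relation on $J$-bit numbers by $O(J^2)$, and our term $J^2$ arises from the same count.

The paper is organized in the following way. Section \ref{sec2} contains the definitions and two elementary lemmas. The martingale estimate is proved in Section \ref{sec3}. In Section \ref{sec4} we apply it to Walsh and Vilenkin series and to variable Hardy spaces. Section \ref{sec5} deals with the trigonometric system.

We write $\N=\{0,1,2,\dots\}$ and $e(t)=e^{2\pi it}$. The indicator of a set $A$ is $\chi_A$, and its cardinality is $\#A$. The letters $c$ and $C$ stand for positive constants whose values may change. They may depend on the orthonormal system, but never on the large parameter $R$ or on the point considered.

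\section{Preliminaries}\label{sec2}

\subsection{Orlicz classes and variable Lebesgue spaces}
We work on a probability space with measure $\PP$ and expectation $\E$. By a \emph{gauge} we mean a nondecreasing function $\varphi:[0,\infty)\to[1,\infty)$. Then $f\in L\varphi(L)$ means that $\E(|f|\varphi(|f|))<\infty$. The gauge $\log^\alpha(e+t)$ gives $L(\log L)^\alpha$.

A \emph{variable exponent} is here a bounded measurable function $p(\cdot)\geq1$. Its essential infimum is $p_-$, and $p'(\cdot)$ is defined by $1/p+1/p'=1$. The space $L_{p(\cdot)}$ consists of the functions $f$ with $\E|f|^{p(\cdot)}<\infty$.

\subsection{Walsh and Vilenkin systems}
Let $m_k\geq2$ $(k\in\N)$ be integers, and let $G=\prod_{k}\Z/m_k\Z$ with its Haar probability measure $\PP$. The coordinates $x_k$ of $x\in G$ are called its digits. Put $M_0=1$ and $M_{k+1}=m_kM_k$. For $n=\sum_kn_kM_k$ with $0\leq n_k<m_k$, let
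$$
r_k(x):=e(x_k/m_k),\qquad w_n:=\prod_kr_k^{n_k}.
$$
The system $(w_n)$ is a \emph{Vilenkin system}, and it is called \emph{bounded} if $\sup_km_k<\infty$. The case $m_k\equiv2$ is the \emph{Walsh system}. Binary expansion transfers every statement about it from $G$ to $[0,1)$. For $f\in L_1$ we set
$$
\widehat f(n):=\E(f\overline{w_n}),\qquad s_nf:=\sum_{\xi=0}^{n-1}\widehat f(\xi)w_\xi .
$$

Let $\F_k$ be generated by the digits $x_0,\dots,x_{k-1}$. The conditional expectation $\E_k$ is the average over the remaining digits, so $\E_kf$ is defined at every point. We write $\Delta_k:=\E_{k+1}-\E_k$. A polynomial is the same thing as a function of finitely many digits.

If $\E f=0$, the maximal function and the square function
$$
M(f):=\sup_k|\E_kf|,\qquad S(f):=\Big(\sum_k|\Delta_kf|^2\Big)^{1/2}
$$
are both at most the variation $\sum_k|\Delta_kf|$. The variable Hardy spaces $H^M_{p(\cdot)}$ and $H^S_{p(\cdot)}$ of \cite{JWWZ} are defined by $M(f)\in L_{p(\cdot)}$ and $S(f)\in L_{p(\cdot)}$, respectively. For $p(\cdot)\equiv1$ both are the space $H_1$.

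The next lemma is a form of the well-known expression of partial sums by martingale transforms; see \cite{SWS}.

\begin{lemma}\label{l-block}
Let $\kappa\in\N$, let $n'\in\N$ be a multiple of $M_\kappa$, and let $\Lambda\subset\{0,\dots,\kappa-1\}$. If $n=n'+\sum_{k\in\Lambda}(m_k-1)M_k$, then
$$
s_nf-s_{n'}f=w_n\sum_{k\in\Lambda}\Delta_k(f\overline{w_n})\qquad(f\in L_1).
$$
\end{lemma}

\begin{proof}
We have $n'\leq\xi<n$ exactly when the highest position $k$ at which the digits of $\xi$ and $n$ differ satisfies $k<\kappa$ and $\xi_k<n_k$. Since $n_k=m_k-1$ for $k\in\Lambda$ and $n_k=0$ for the other $k<\kappa$, this simply means that $k\in\Lambda$. For a fixed $k$, the corresponding characters $w_\xi\overline{w_n}$ form an orthonormal basis of the range of $\Delta_k$. The coefficient of $f\overline{w_n}$ with respect to $w_\xi\overline{w_n}$ is $\widehat f(\xi)$, and the formula follows.
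\end{proof}

\subsection{A condensation lemma}
The following standard argument reduces our theorems to statements about polynomials. It applies to a Vilenkin system, and also to the trigonometric system on $\T=\mathbb R/\Z$ with $s_nf(t)=\sum_{|\xi|\leq n}\widehat f(\xi)e(\xi t)$.

\begin{lemma}\label{l-cond}
Suppose that, for every $R$ in an infinite subset of $\N$, we are given a polynomial $P_R$, a function $W_R\geq|P_R|$, an integer $N_R$ and positive numbers $H_R,V_R$ such that $H_R\to\infty$ and
\begin{enumerate}
\item[(i)] $\widehat{P_R}(n)=0$ unless $R<|n|<N_R$;
\item[(ii)] $\|W_R\|_1\leq1$ and $W_R\leq H_R$;
\item[(iii)] $\max_n|s_nP_R(x)|\geq V_R$ for every $x$.
\end{enumerate}
Let $\varphi,\psi$ be gauges with $\varphi(H_R)\psi(N_R)=o(V_R)$. Then there are $R_1<R_2<\cdots$ and $c_j>0$ such that $F:=\sum_jc_jW_{R_j}$ belongs to $L\varphi(L)$ and $f:=\sum_jc_jP_{R_j}$ satisfies \eqref{div}.
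\end{lemma}

\begin{proof}
We write the subscript $j$ in place of $R_j$ and put $N_0=H_0=0$. Choose $R_j$ inductively so that
$$
R_j\geq N_{j-1},\qquad H_j\geq H_{j-1}+1,\qquad V_j\geq j2^{j+2}\varphi(H_j)\psi(N_j).
$$
Let $c_j:=2^{-j-1}/\varphi(H_j)$. Then $\sum_jc_j\leq1/2$, so both series converge in $L_1$.

If $0<F(x)<\infty$, take $l$ with $H_{l-1}<F(x)\leq H_l$. The terms with $j<l$ contribute at most $H_{l-1}/2\leq F(x)/2$ to $F(x)$. Hence
$$
F(x)\varphi(F(x))\leq2\sum_{j\geq l}c_j\varphi(H_j)W_j(x)\leq\sum_j2^{-j}W_j(x),
$$
and so $F\in L\varphi(L)$.

By (i), we have $s_nf-s_{N_{j-1}}f=c_js_nP_j$ for $N_{j-1}\leq n\leq N_j$, and the maximum in (iii) is attained in this range. For every $x$, some $n$ in the range therefore satisfies
$$
|s_nf(x)|\geq c_jV_j/2\geq j\psi(N_j)\geq j\psi(n).
$$
Since $N_j\to\infty$, this proves \eqref{div}.
\end{proof}

\section{Martingales of large variation}\label{sec3}

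In this section $G$ is an arbitrary Vilenkin group, $R=2^q\geq8$ and $J:=R/8$. We fix sets of indices
$$
A_1<B_1<A_2<B_2<\dots<A_J<B_J,\qquad\#A_j=q,\quad\#B_j=R,
$$
where $A<B$ means that every element of $A$ is smaller than every element of $B$. The sets need not be intervals. Put $B:=B_1\cup\dots\cup B_J$, so that $\#B=R^2/8$.

\subsection{The variation of a majority}
For $1\leq j\leq J$, let
$$
Z_j:=\sum_{k\in B_j}\Re r_k,\qquad b_j:=\chi_{\{Z_j>0\}},\qquad Y_j:=\sum_{k\in B_j}|\Delta_kb_j|.
$$
These functions depend only on the digits with indices in $B_j$. In particular, $Y_1,\dots,Y_J$ are independent.

\begin{lemma}\label{l-maj}
The set
$$
\mathcal E:=\Big\{\sum_{j=1}^JY_j<\frac{J\sqrt R}{20}\Big\}
$$
satisfies $\PP(\mathcal E)\leq e^{-J/200}$.
\end{lemma}

\begin{proof}
The functions $\epsilon_k:=\Re r_k$ are independent, and they satisfy $\E\epsilon_k=0$, $|\epsilon_k|\leq1$ and $\E\epsilon_k^2\geq1/2$. Thus $\E Z_j^2\geq R/2$ and $\E Z_j^4\leq3R^2$. By H\"older's inequality,
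$$
\E|Z_j|\geq(\E Z_j^2)^{3/2}(\E Z_j^4)^{-1/2}\geq\sqrt R/5 .
$$
Since $\Delta_k\epsilon_k=\epsilon_k$, we have $\E(\epsilon_k\Delta_kb_j)=\E(\epsilon_kb_j)$. It follows that
$$
\E Y_j\geq\sum_{k\in B_j}\E(\epsilon_k\Delta_kb_j)=\E(Z_jb_j)=\tfrac12\E|Z_j|\geq\sqrt R/10 .
$$
By the Cauchy--Schwarz inequality and orthogonality,
$$
\E Y_j^2\leq R\sum_{k\in B_j}\E|\Delta_kb_j|^2=R\,\E|b_j-\E b_j|^2\leq R/4 .
$$
Take $\lambda:=1/(5\sqrt R)$. The inequality $e^{-s}\leq1-s+s^2/2$ for $s\geq0$ gives
$$
\E e^{-\lambda Y_j}\leq1-\tfrac1{50}+\tfrac1{200}\leq e^{-3/200}.
$$
By independence and Markov's inequality, $\PP(\mathcal E)\leq e^{J/100}e^{-3J/200}=e^{-J/200}$.
\end{proof}

\subsection{Switching the majorities on and off}
The digits with indices in $A_j$ jointly take $Q\geq2^q=R$ equally likely values. Divide these values into $R$ classes, each of size at most $\lceil Q/R\rceil\leq2Q/R$. This defines a \emph{label} $h_j:G\to\{1,\dots,R\}$, which depends only on these digits and satisfies
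\begin{equation}\label{label}
\PP(h_j=a)\leq2/R\qquad(1\leq a\leq R).
\end{equation}
Fix a complex number $\zeta$ with $|\zeta|=1$ and $|\zeta-1|\geq1$. Define
\begin{equation}\label{phi}
\phi_{j,a}:=1+(\zeta-1)\,b_j\,\chi_{\{h_j=a\}},\qquad
\Phi_x:=\prod_{j=1}^J\phi_{j,h_j(x)}\qquad(x\in G).
\end{equation}
Each $\phi_{j,a}$ takes only the values $1$ and $\zeta$, so $|\Phi_x|=1$. We estimate the variation of the martingale $(\E_k\Phi_x)_k$ at the point $x$ itself.

\begin{theorem}\label{t-var}
For every $x\in G\setminus\mathcal E$,
$$
\sum_{k\in B}\big|(\Delta_k\Phi_x)(x)\big|\geq\frac{R^{3/2}}{320}.
$$
\end{theorem}

\begin{proof}
Put $a_j:=h_j(x)$ and let $k\in B_j$. The label $h_j$ and the factors $\phi_{i,a_i}$ with $i<j$ are $\F_k$-measurable. The factors with $i>j$ depend on disjoint sets of digits, all with indices greater than $\max B_j$. Therefore
$$
\Delta_k\Phi_x=\Big(\prod_{i<j}\phi_{i,a_i}\Big)\,(\zeta-1)\,\chi_{\{h_j=a_j\}}\,(\Delta_kb_j)\,\prod_{i>j}\E\phi_{i,a_i}.
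$$
The first product has modulus $1$, and the indicator equals $1$ at $x$. By \eqref{label}, $|\E\phi_{i,a_i}|\geq1-4/R$, so the last product has modulus at least $1-4J/R=1/2$. Hence
$$
|(\Delta_k\Phi_x)(x)|\geq\tfrac12|\Delta_kb_j(x)|.
$$
Summing over $k\in B_j$ and over $j$, we obtain the lower bound $\frac12\sum_jY_j(x)$. For $x\notin\mathcal E$ this is at least $J\sqrt R/40=R^{3/2}/320$.
\end{proof}

\section{Applications in Walsh--Fourier analysis}\label{sec4}

\subsection{Polynomials with large partial sums}
We now realize all the functions $\Phi_x$, together with all choices of the coefficients in Lemma \ref{l-block}, by means of one polynomial. Only $R^2/4$ further digits are needed.

\begin{proposition}\label{p-poly}
Consider any Vilenkin system. For every sufficiently large $R=2^q$ there is a polynomial $P_R$ such that conditions {\rm(i)--(iii)} of Lemma \ref{l-cond} hold for some $N_R$, with
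$$
W_R=\sum_k|\Delta_kP_R|,\qquad V_R=cR^{3/2},\qquad H_R=\exp(CR^2\log R).
$$
If $\liminf_km_k<\infty$, one can take $H_R=\exp(CR^2)$. If the system is bounded, one can also take $N_R\leq\exp(CR^2)$. For the Walsh system, $P_R$ is real-valued.
\end{proposition}

\begin{proof}
The proof has four steps.

\smallskip
\noindent\textbf{Step 1: choice of the digits.}
We choose sets $A_j,B_j$ as in Section \ref{sec3} and put $\kappa:=1+\max B_J$. We also choose a set $I$ of $2JR=R^2/4$ indices, all at least $\kappa$. Its elements are named
$$
i(k)\quad(k\in B),\qquad\qquad i(j,a)\quad(1\leq j\leq J,\ 1\leq a\leq R).
$$
Altogether at most $R^2/2$ indices are used. There are two cases.

(a) If $\liminf_km_k<\infty$, some value $m$ occurs infinitely often among the $m_k$. We use only indices with $m_k=m$, and we set
$$
\zeta:=e(\lfloor m/2\rfloor/m),\qquad\eta:=0.
$$
If $m^*:=\sup_km_k<\infty$, we take instead the value $m$ that occurs most often among the first $m^*R^2$ terms. It occurs there at least $R^2$ times, so all the indices can be taken less than $m^*R^2$.

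(b) If $m_k\to\infty$, we use only indices with $m_k\geq4R^4$, and we set
$$
\zeta:=-1,\qquad\eta:=R^{-4}.
$$

In both cases $|\zeta|=1$ and $|\zeta-1|\geq1$, so Theorem \ref{t-var} applies.

\smallskip
\noindent\textbf{Step 2: the density $g$.}
To each $i\in I$ we assign a unimodular $\F_\kappa$-measurable function $\tau_i$ and a set $D_i$ by
$$
\tau_{i(k)}:=\overline{r_k},\qquad\tau_{i(j,a)}:=\phi_{j,a},\qquad
D_i:=\{|\overline{r_i}-\tau_i|\leq\eta\}.
$$
In case (a), the values of $\tau_i$ are $m$th roots of unity, so $\E_\kappa\chi_{D_i}=1/m$. In case (b), the points of the unit circle within distance $\eta$ of a given one form an arc of normalized length at least $\eta/\pi$. This arc contains at least $\lfloor m_i\eta/\pi\rfloor\geq m_i\eta/7$ of the $m_i$th roots of unity, so $\E_\kappa\chi_{D_i}\geq\eta/7$. Define
$$
g:=\prod_{i\in I}\frac{\chi_{D_i}}{\E_\kappa\chi_{D_i}}\geq0 .
$$
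Given $\F_\kappa$, the factors are independent and have mean $1$. Consequently $\|g\|_1=1$. Moreover,
\begin{equation}\label{height}
\|g\|_\infty\leq m^{R^2/4}\ \text{ in case (a)},\qquad\|g\|_\infty\leq(7R^4)^{R^2/4}\ \text{ in case (b)}.
\end{equation}
For every $U\subset I$, conditional independence also gives
$$
\E_\kappa\Big(g\prod_{i\in U}\overline{r_i}\Big)=\prod_{i\in U}\frac{\E_\kappa(\overline{r_i}\chi_{D_i})}{\E_\kappa\chi_{D_i}} .
$$
The $i$th factor on the right has modulus at most $1$ and differs from $\tau_i$ by at most $\eta$. Hence
\begin{equation}\label{approx}
\Big|\E_\kappa\Big(g\prod_{i\in U}\overline{r_i}\Big)-\prod_{i\in U}\tau_i\Big|\leq\frac{\eta R^2}4 .
\end{equation}

\smallskip
\noindent\textbf{Step 3: partial sums of $g$.}
Fix $x\notin\mathcal E$. Every finite family of complex numbers $z_k$ has a subfamily whose sum has modulus at least $\frac14\sum_k|z_k|$; this is seen by considering the positive and negative parts of $\Re z_k$ and $\Im z_k$. By Theorem \ref{t-var}, there is therefore a set $\Lambda\subset B$ with
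\begin{equation}\label{subset}
\Big|\sum_{k\in\Lambda}(\Delta_k\Phi_x)(x)\Big|\geq\frac{R^{3/2}}{1280}.
\end{equation}
Put
$$
U:=\{i(k):k\in\Lambda\}\cup\{i(j,h_j(x)):1\leq j\leq J\},
$$
$$
n':=\sum_{i\in U}M_i,\qquad n:=n'+\sum_{k\in\Lambda}(m_k-1)M_k .
$$
Since $r_k^{m_k-1}=\overline{r_k}$, we have
$$
\overline{w_n}=\prod_{k\in\Lambda}r_k\prod_{i\in U}\overline{r_i}.
$$
For $k\in\Lambda$ the factor $r_k$ is cancelled by $\tau_{i(k)}$, and so
$$
\prod_{k\in\Lambda}r_k\prod_{i\in U}\tau_i=\prod_{j=1}^J\phi_{j,h_j(x)}=\Phi_x .
$$
Thus \eqref{approx} yields $\|\E_\kappa(g\overline{w_n})-\Phi_x\|_\infty\leq\eta R^2/4$. For $k<\kappa$ we have $\Delta_k=\Delta_k\E_\kappa$, and $\Delta_k$ has norm at most $2$ on $L_\infty$. By Lemma \ref{l-block} and \eqref{subset},
\begin{equation}\label{large}
|s_ng(x)-s_{n'}g(x)|\geq\frac{R^{3/2}}{1280}-2\cdot\frac{R^2}8\cdot\frac{\eta R^2}4\geq\frac{R^{3/2}}{1280}-1 .
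\end{equation}

\smallskip
\noindent\textbf{Step 4: the exceptional set and the spectrum.}
Let $g':=R^{3/2}\chi_{\mathcal E}$. By Lemma \ref{l-maj}, $\|g'\|_1\leq R^{3/2}e^{-R/1600}\leq1$ for large $R$. Choose $\nu\geq R$ greater than all the indices used so far; in the bounded case take $\nu:=m^*R^2$. The functions $g$ and $g'$ are $\F_\nu$-measurable, and $n'\leq n<M_\nu$ in Step 3. Define
$$
P_R:=\tfrac12(r_\nu g+r_{\nu+1}g'),\qquad N_R:=M_{\nu+2}.
$$
The two summands are martingale differences. Their spectra lie in $[M_\nu,2M_\nu)$ and $[M_{\nu+1},2M_{\nu+1})$, respectively. This gives (i), and it shows that $W_R=\frac12(g+g')\geq|P_R|$. Condition (ii), with the stated values of $H_R$, now follows from \eqref{height}. In the bounded case, $N_R\leq(m^*)^{m^*R^2+2}$.

Finally, $w_{M_\nu+\xi}=r_\nu w_\xi$ for $\xi<M_\nu$, and therefore
\begin{align*}
s_{M_\nu+n}P_R-s_{M_\nu+n'}P_R&=\tfrac12r_\nu(s_ng-s_{n'}g),\\
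s_{M_{\nu+2}}P_R-s_{M_{\nu+1}}P_R&=\tfrac12r_{\nu+1}g'.
\end{align*}
For $x\notin\mathcal E$, the first identity and \eqref{large} give (iii). For $x\in\mathcal E$, the second identity gives (iii). For the Walsh system all the functions involved are real.
\end{proof}

\begin{remark}
For the Walsh system, the density $g$ is the Riesz product
$$
g=\prod_{k\in B}\big(1+r_kr_{i(k)}\big)\prod_{j=1}^J\prod_{a=1}^R\big(1+\phi_{j,a}\,r_{i(j,a)}\big),
$$
and in Step 3 we have exactly $\E_\kappa(gw_n)=\Phi_x$. The first product makes the coefficients of the martingale transform free. The second one encodes the functions $\Phi_x$.
\end{remark}

\subsection{Everywhere divergence}
We can now prove the main result of the paper.

\begin{theorem}\label{t-main}
Consider the Walsh system or any bounded Vilenkin system. Let $\varphi,\psi$ be gauges with
$$
\varphi(t)\psi(t)=o\big((\log t)^{3/4}\big)\qquad(t\to\infty).
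$$
Then there is a function $f$ with $\E f=0$ and $\sum_k|\Delta_kf|\in L\varphi(L)$ such that
$$
\limsup_{n\to\infty}\frac{|s_nf(x)|}{\psi(n)}=\infty\qquad\text{for every }x\in G.
$$
In particular, $f$, $M(f)$ and $S(f)$ belong to $L\varphi(L)$, and $f\in H_1$. For the Walsh system, $f$ is real-valued.
\end{theorem}

\begin{proof}
For the polynomials of Proposition \ref{p-poly},
$$
\varphi(H_R)\psi(N_R)\leq\varphi(e^{CR^2})\psi(e^{CR^2})=o(R^{3/2})=o(V_R).
$$
So Lemma \ref{l-cond} applies. Its functions $f$ and $F$ satisfy $\E f=0$ and $\sum_k|\Delta_kf|\leq\sum_jc_jW_{R_j}=F$.
\end{proof}

Taking $\psi=1$ and then $\varphi=1$, we obtain the following two statements.

\begin{corollary}
Let $0<\alpha<3/4$. There is a function in $L(\log L)^\alpha$ whose Walsh--Fourier series diverges unboundedly at every point. There is also a function $f\in L_1$ whose Walsh--Fourier partial sums satisfy $\limsup_n|s_nf(x)|/(\log n)^\alpha=\infty$ at every point.
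\end{corollary}

For an arbitrary generating sequence we have no control of $N_R$, but this does not matter when $\psi=1$.

\begin{theorem}\label{t-vil}
Consider an arbitrary Vilenkin system, and let $\varphi$ be a gauge with
$$
\varphi(t)=o\big((\log t/\log\log t)^{3/4}\big).
$$
Then there is a function $f\in L\varphi(L)\cap H_1$ with $\sup_n|s_nf(x)|=\infty$ for every $x\in G$. If $\liminf_km_k<\infty$, it is enough to assume that $\varphi(t)=o((\log t)^{3/4})$.
\end{theorem}

\begin{proof}
If $H_R=\exp(CR^2\log R)$, then $\log H_R/\log\log H_R\leq CR^2$. Thus, in both situations, $\varphi(H_R)=o(R^{3/2})$ for the polynomials of Proposition \ref{p-poly}. We conclude as in Theorem \ref{t-main}, with $\psi=1$.
\end{proof}

\begin{remark}
Let $\alpha_*$ be the infimum of those $\alpha$ for which every function in $L(\log L)^\alpha$ has an almost everywhere convergent Walsh--Fourier series. Theorem \ref{t-main} and Sj\"olin's theorem \cite{Sj} give $3/4\leq\alpha_*\leq1$. We do not determine $\alpha_*$ here.
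\end{remark}

\subsection{Variable Hardy spaces with $p_-=1$}
If $p_->1$, then $L_{p(\cdot)}\subset L_{p_-}$, and Walsh--Fourier series converge almost everywhere. When $p_-=1$, we measure the size of the set on which $p(\cdot)$ is close to $1$ by the condition
\begin{equation}\label{tail}
\PP(p'(\cdot)>t)\leq t^{-\beta t}\qquad\text{for all sufficiently large }t.
\end{equation}
No regularity of $p(\cdot)$ is assumed or asserted below.

\begin{corollary}
Consider the Walsh system.
\begin{enumerate}
\item If $0<\beta<3/4$, there are a variable exponent with $1<p(x)\leq2$ that satisfies \eqref{tail}, and a function $f\in H^M_{p(\cdot)}\cap H^S_{p(\cdot)}$ whose Fourier series diverges everywhere.
\item If $\beta>1$ and $p(\cdot)$ satisfies \eqref{tail}, then the Fourier series of every $f\in L_{p(\cdot)}$ converges almost everywhere.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\beta<\gamma<3/4$, and take $f$ from Theorem \ref{t-main} with $\varphi(t)=\log^\gamma(e+t)$ and $\psi=1$. Put $F:=e^e+\sum_k|\Delta_kf|$, redefined as $e^e$ on the null set where the sum is infinite. Let
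$$
p(\cdot):=1+\gamma\,\frac{\log\log F}{\log F}.
$$
Then $1<p(x)\leq2$, and $F^{p(\cdot)}=F\log^\gamma F$ is integrable. So $M(f)$ and $S(f)$ belong to $L_{p(\cdot)}$. If $p'(x)>t$, then $\log F(x)>\gamma(t-1)\log\log F(x)\geq\gamma(t-1)$. For large $t$ it follows that
$$
\log F(x)>\gamma(t-1)\log(\gamma(t-1))\geq\beta t\log t+\log\|F\|_1 .
$$
Markov's inequality now gives \eqref{tail}.

(2) Let $1<\gamma<\gamma'<\beta$, and consider a point at which $u:=|f(x)|\geq e^e$ and $p(x)>1$. If $u\log^\gamma u>u^{p(x)}$, then $\log u<\gamma p'(x)\log\log u$, because $p-1\geq1/p'$. This implies that $u\log^\gamma u\leq C\exp(\gamma'p'(x)\log p'(x))$, with $C$ depending only on $\gamma$ and $\gamma'$. The last function is integrable by \eqref{tail}. Hence $f\in L(\log L)^\gamma\subset L\log L\log\log L$. By Sj\"olin's theorem \cite{Sj}, the Walsh--Fourier series of every function in the latter class converges almost everywhere.
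\end{proof}

\section{Applications to trigonometric Fourier series}\label{sec5}

For the trigonometric system we have no counterpart of the free coefficients in Lemma \ref{l-block}, and we use only the labels. They are stored in the binary digits of a small displacement of each atom of a measure. In this way each value of a label costs a bounded number of binary digits of the frequency, and no iterated logarithm appears.

\subsection{A measure with large partial sums}
Let $R$ be a large integer, $J:=\lfloor R/120\rfloor$ and $N:=R^J$. For $y=(y_1,\dots,y_J)\in\{0,\dots,R-1\}^J$, put
$$
\theta(y):=\sum_{j=1}^Jy_jR^{-j},\qquad v(y):=\sum_{j=1}^J2^{-2jR-y_j-1}.
$$
The points $\theta(y)$ run through the multiples of $1/N$ in $[0,1)$, and $0<v(y)\leq2^{-2R}$. Define a probability measure on $\T$ and its one-sided partial sums by
$$
\mu:=\frac1N\sum_y\delta_{\theta(y)+v(y)/N},\qquad\Sigma_n(t):=\sum_{\xi=0}^{n-1}\widehat\mu(\xi)e(\xi t).
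$$
Let $L:=2^{2JR+R+1}N$. For large $R$ we have $10L\leq e^{R^2}$.

We use the kernel
$$
K(s):=\frac1{e(s)-1}=-\frac12-\frac i2\cot\pi s .
$$
It satisfies $|K(s)|\leq C\dist(s,\Z)^{-1}$ and $|K'(s)|\leq C\dist(s,\Z)^{-2}$. The partial fraction expansion of $1/(z^P-1)$ gives
\begin{equation}\label{period}
\frac1P\sum_{l=0}^{P-1}K(s-l/P)=K(Ps)\qquad(P\geq1,\ Ps\notin\Z).
\end{equation}

\begin{proposition}\label{p-trig}
Let $R$ be sufficiently large. If $1/8\leq\dist(Nt,\Z)\leq3/8$ and $|\omega|=1$, then there is $n\leq L$ such that $|\Re(\omega\Sigma_n(t))|\geq cR$.
\end{proposition}

\begin{proof}
The proof has three steps.

\smallskip
\noindent\textbf{Step 1: choice of the frequency.}
For $1\leq j\leq J$, let $t_j\in[0,1)$ be the fractional part of $R^jt$. Let $a_j\in\{0,\dots,R-1\}$ be the residue of $\lfloor R^jt\rfloor+2$ modulo $R$. Then
\begin{equation}\label{digit}
R^{j-1}t\equiv\frac{a_j-2+t_j}R\pmod 1 .
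\end{equation}
Put $u:=\sum_j2^{2jR+a_j}$. We shall take $n=N(u+\sigma)$ with $\sigma\in\{0,1\}$, so that $n\leq L$. Consider
$$
uv(y)=\sum_{l,j=1}^J2^{2(l-j)R+a_l-y_j-1}.
$$
The terms with $l>j$ are integers. The terms with $l<j$ add up to at most $J^22^{-R}$. The term with $l=j$ is an integer if $y_j<a_j$, and it is at most $2^{-R/4}$ if $y_j>a_j+R/4$. For $0\leq r<R$, define
$$
\phi_j(r):=\begin{cases}e(-2^{a_j-r-1}),&a_j\leq r\leq a_j+R/4,\\1,&\text{otherwise},\end{cases}
$$
and let $\Phi(y):=\prod_j\phi_j(y_j)$. The above observations show that
\begin{equation}\label{phase}
\big|e(-(u+\sigma)v(y))-\Phi(y)\big|\leq CR^22^{-R/4}.
\end{equation}
We also have
\begin{equation}\label{small}
\phi_j(a_j)=-1,\qquad\sum_{r=0}^{R-1}|\phi_j(r)-1|\leq\sum_{s\geq0}\pi2^{-s}=2\pi .
\end{equation}

\smallskip
\noindent\textbf{Step 2: reduction to a conjugate sum.}
Summing a geometric progression and using $n\theta(y)\in\Z$, we get
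$$
\Sigma_n(t)=\frac1N\sum_y\Big(e(nt)\,e(-(u+\sigma)v(y))-1\Big)K\Big(t-\theta(y)-\frac{v(y)}N\Big).
$$
Let $d_y:=\dist(t-\theta(y),\Z)$. Since $\dist(Nt,\Z)\geq1/8$,
$$
d_y\geq\frac1{8N},\qquad\frac1N\sum_yd_y^{-1}\leq C\log N\leq CR^2,\qquad\frac1{N^2}\sum_yd_y^{-2}\leq C .
$$
So deleting $v(y)/N$ from the argument of $K$ changes the sum by $O(2^{-2R})$. Using \eqref{phase} then changes it by $O(R^42^{-R/4})$. By \eqref{period}, $N^{-1}\sum_yK(t-\theta(y))=K(Nt)=O(1)$. Therefore
\begin{equation}\label{reduce}
\Sigma_n(t)=e(nt)T+O(1),\qquad\text{where}\quad T:=\frac1N\sum_y\Phi(y)K(t-\theta(y)).
\end{equation}

\smallskip
\noindent\textbf{Step 3: estimate for $T$.}
Put
$$
\Psi_j:=\prod_{l>j}\phi_l(y_l),\qquad\eta_j:=\sum_{l>j}y_lR^{j-l}\in[0,1),
$$
and let $\E$ denote the average over $y$. By \eqref{small}, $\E|\Psi_j-1|\leq2\pi J/R$. We use the telescoping identity
$$
\Phi-1=\sum_{j=1}^J(\phi_j(y_j)-1)\Psi_j .
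$$
Its $j$th term does not depend on $y_1,\dots,y_{j-1}$. Averaging over these variables by \eqref{period} with $P=R^{j-1}$, and applying \eqref{digit}, we find that
$$
T-K(Nt)=\sum_{j=1}^J\E\Big[(\phi_j(y_j)-1)\,\Psi_j\,K\Big(\frac{a_j-2+t_j-y_j-\eta_j}R\Big)\Big].
$$
Only the values $y_j=a_j+s$ with $0\leq s\leq\min(R/4,R-1-a_j)$ contribute, and $s=0$ is always among them. For these $s$, the number $\lambda_{j,s}:=s+2+\eta_j-t_j$ satisfies $s+1\leq\lambda_{j,s}\leq s+3\leq R/2$. Hence
$$
\frac1RK\Big(-\frac{\lambda_{j,s}}R\Big)=\frac i{2\pi\lambda_{j,s}}+O\Big(\frac1R\Big).
$$
Together with \eqref{small} and $J\leq R$, this gives
$$
2\pi i\,T=\sum_{j=1}^J\sum_s\big(1-\phi_j(a_j+s)\big)\,\E\frac{\Psi_j}{\lambda_{j,s}}+O(1).
$$
Replacing $\Psi_j$ by $1$ changes the $j$th inner sum by at most $4\pi^2J/R\leq1/3$. After this replacement, all its terms have nonnegative real part, and the term $s=0$ is at least $2/3$. Consequently $2\pi|T|\geq J/3-C$, and so $|T|\geq cR$ for large $R$.

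To finish, let $z:=\omega\,e(Nut)T$ and $\vartheta:=2\pi Nt$. By \eqref{reduce}, the two choices of $\sigma$ give
$$
\omega\Sigma_{Nu}(t)=z+O(1),\qquad\omega\Sigma_{N(u+1)}(t)=e^{i\vartheta}z+O(1).
$$
The assumption on $t$ means that $|\sin\vartheta|\geq1/\sqrt2$. Since $\Re(e^{i\vartheta}z)=\cos\vartheta\,\Re z-\sin\vartheta\,\Im z$, we obtain $|z|\leq4\max(|\Re z|,|\Re(e^{i\vartheta}z)|)$. Thus one of the two choices has the required property.
\end{proof}

\subsection{Everywhere divergence}

\begin{theorem}\label{t-trig}
Let $\varphi,\psi$ be gauges with
$$
\varphi(t)\psi(t)=o\big(\sqrt{\log t}\,\big)\qquad(t\to\infty).
$$
Then there is a real-valued function $f\in L\varphi(L)$ on $\T$ whose trigonometric Fourier partial sums satisfy
$$
\limsup_{n\to\infty}\frac{|s_nf(t)|}{\psi(n)}=\infty\qquad\text{for every }t\in\T .
$$
\end{theorem}

\begin{proof}
Let $\mathcal K_L$ be the Fej\'er kernel with coefficients $\max(1-|\xi|/L,0)$, and put $Q:=\mu*(2\mathcal K_{2L}-\mathcal K_L)$. Then $\widehat Q(\xi)=\widehat\mu(\xi)$ for $|\xi|\leq L$, and $\widehat Q(\xi)=0$ for $|\xi|\geq2L$. Moreover, $\|Q\|_1\leq3$ and $\|Q\|_\infty\leq3L$. Define
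$$
P_R(t):=\frac16\Re\Big[e(3Lt)\,Q(t)+e(8Lt)\,Q\Big(t-\frac1{4N}\Big)\Big].
$$
The two terms in the brackets have their spectra in $(L,5L)$ and $(6L,10L)$, respectively. So conditions (i) and (ii) of Lemma \ref{l-cond} hold with $W_R=|P_R|$, $N_R=10L$ and $H_R=e^{R^2}$. For $n\leq L$,
\begin{align*}
s_{3L+n-1}P_R(t)-s_{3L-1}P_R(t)&=\tfrac16\Re\big(e(3Lt)\,\Sigma_n(t)\big),\\
s_{8L+n-1}P_R(t)-s_{8L-1}P_R(t)&=\tfrac16\Re\big(e(8Lt)\,\Sigma_n(t-\tfrac1{4N})\big).
\end{align*}
For every $t$, at least one of the points $t$ and $t-1/(4N)$ satisfies the hypothesis of Proposition \ref{p-trig}. Hence (iii) holds with $V_R=cR$. Finally,
$$
\varphi(H_R)\psi(N_R)\leq\varphi(e^{R^2})\psi(e^{R^2})=o(R),
$$
and Lemma \ref{l-cond} gives the required function.
\end{proof}

\end{document}
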